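\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\bu}{\boldsymbol u}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\be}{\boldsymbol e}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bg}{\boldsymbol g}
\newcommand{\bV}{\boldsymbol V}
\newcommand{\bW}{\boldsymbol W}
\newcommand{\bff}{\boldsymbol f}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{Theorem}{Theorem}
\newtheorem{lema}{Lemma}
\newtheorem{prop}{Proposition}
\newcounter{remark}
\newenvironment{remark}{\refstepcounter{remark}\par\medskip\noindent{\bf Remark\ \theremark}\ }{\par\medskip}
\newenvironment{proof}{\par\noindent{\bf Proof}\ }{\hfill$\Box$\par\medskip}

\title{Finite predictability with regular data: the three-dimensional Navier--Stokes equations cannot be approximated uniformly in the viscosity}
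\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The constants in viscosity-independent error bounds for the Navier--Stokes equations contain norms of the unknown solution. It is shown that in three dimensions these norms cannot be replaced by $C^s$ norms of the data, for any $s$ and for any discretization that samples the force linearly. The flows start from rest, in the whole space or in a ball with free-slip conditions. On a bounded set of $C^s$ forces, every method that uses a fixed number of linear functionals of the force has a worst-case velocity error in $L^\infty(0,T;L^2)$ of at least a fixed positive constant once the viscosity is small. The constant does not depend on the number of functionals. The reason is a finite predictability time in the sense of Lorenz: there are smooth solutions of the Euler equations that move a fixed distance apart although their forces are bounded and arbitrarily close in $C^s$. In the limit one obtains two different energy-balanced solutions of the Euler equations with zero initial velocity and the same $C^s$ force. Both are strong vanishing viscosity limits with forces converging in $C^s$.
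\end{abstract}

\section{Introduction}

Let $\Omega$ be either ${\mathbb R}^3$ or a ball in ${\mathbb R}^3$. An incompressible fluid of viscosity $\nu>0$ that is set in motion by a body force $\bff$ obeys
\begin{align}
\partial_t\bu-\nu\Delta\bu+(\bu\cdot\nabla)\bu+\nabla p&=\bff&&\text{in }(0,T)\times\Omega,\nonumber\\
\nabla\cdot\bu&=0&&\text{in }(0,T)\times\Omega,\label{NS}\\
\bu(0,\cdot)&=\boldsymbol 0&&\text{in }\Omega.\nonumber
\end{align}
In the ball, the free-slip conditions $\bu\cdot\bn=0$ and $({\mathbb D}(\bu)\bn)\times\bn=\boldsymbol 0$ are imposed, where ${\mathbb D}$ is the symmetric gradient. Solutions are understood in the sense of Leray and Hopf. For $\nu=0$ one obtains the Euler equations, for which only the first boundary condition is kept.

A main goal of the numerical analysis of flows at high Reynolds number is an error bound that does not deteriorate as $\nu\to0$. De Frutos, Garc\'{\i}a-Archilla, John and Novo \cite{FGJN} proved that inf-sup stable elements of degree $k$ with grad-div stabilization have a velocity error of order $h^k$ in $L^\infty(0,T;L^2)$, with no negative power of $\nu$ in the constant. Bounds of this kind hold for many other methods, see \cite{BF,SL} and the survey \cite{GJN}. Their constants contain higher Sobolev norms of $\bu$ and an exponential of $\int_0^T\|\nabla\bu\|_\infty\,dt$. As is pointed out in \cite{FGJN}, the viscosity may re-enter through these quantities. This leaves open whether the accuracy of a simulation can be guaranteed, for all small $\nu$, from the data alone. The answer is positive for smooth periodic data in two dimensions, and for short times in three, because the norms of $\bu$ are then bounded independently of $\nu$.

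The present paper shows that the answer is negative in three dimensions, even in the absence of no-slip walls. For every integer $s$ and every $T>0$ there are constants $B$ and $c>0$ with the following property. Given $m$, if $\nu$ is small enough, then every method that accesses the force through $m$ linear functionals satisfies
\begin{equation}\label{eq:intro}
\sup\left\{\|\bu-\bu_h\|_{L^\infty(0,T;L^2)}\ :\ \bff\text{ smooth},\ \|\bff\|_{C^s([0,T]\times\Omega)}\le B\right\}\ge c .
\end{equation}
The constant $c$ is independent of $m$, so that there is no convergence uniform in $\nu$, at any rate. The mesh, the polynomial degree, the stabilization or turbulence model and the time integrator are arbitrary, and they may depend on $\nu$.

Behind \eqref{eq:intro} is a property of the equations themselves. Lorenz \cite{Lorenz} argued that an error at arbitrarily small scales can reach the large scales of a flow in a finite time. Whether this happens for the Navier--Stokes equations is discussed in \cite{PDS}, and evidence from turbulence models is given, e.g., in \cite{BMEG}. Here the effect is proved in the limit $\nu\to0$ for flows that start from rest, with forces that converge in $C^s$. The small scales are not present in the data. They are created by the flow.

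Two groups of results are close to this one. In the first group, solutions separate from singular data. Examples are the non-uniqueness theorems with singular forces \cite{Vishik,ABC} and with singular initial velocities \cite{CP,CIJP,HQSZ}. The idea of passing a perturbation from small to large scales through a hierarchy of structures appears in \cite{CP,HQSZ} and in the planar constructions of Coiculescu, of Choi, and of Hou, Qin, Song and Zhang, which are reviewed in \cite[Section~1]{AlBuCo}. Admissible weak solutions of the Euler equations can be non-unique for non-Lipschitz initial velocities \cite{DLS,Arm}, but this gives no information on smooth solutions with smooth data.

The second group concerns blow-up from regular data. The cascade of layers of C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CMZ,CLMZ} was developed by Alp\"oge and Buckmaster into blow-up with smooth forces for the Boussinesq and the axisymmetric Euler equations \cite{AB1,AB2}. For the unforced Euler equations see \cite{AlBuCo,Zheng} and the manuscript of OpenAI discussed there. These theorems describe the flow up to the singular time. Blow-up implies linear instability \cite{VV}, but it does not by itself imply that a vanishing perturbation produces a nonvanishing error. For \eqref{eq:intro}, two solutions have to be controlled past the singular time. To the best of my knowledge, neither \eqref{eq:intro} nor the finite predictability time has been proved before for regular data.

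The flows used here are axisymmetric. Their swirl $\Gamma=ru_\theta$ acts on the meridional motion only through $\Gamma^2$. A small oscillation of $\Gamma$ around the value zero is therefore almost inert, even if its gradient is very large. Adding a small smooth swirl makes it centrifugally unstable, with a very large growth rate. Such an oscillation is an amplifier that a small smooth force can switch on and off.

In Section~\ref{sec:ref}, a tree of these amplifiers is built in finite time with forces bounded in $C^s$. The amplification of each wave by the preceding one, the shooting argument that stops its vorticity, and the use of high order corrections follow ideas of \cite{CMZ,CLMZ,AB1,AB2}. The new features are that the instability is switched locally and that the waves stay inert afterwards. No result of those papers is used.

Section~\ref{sec:diff} contains the main argument. The amplifiers are switched on one after the other, from the finest to the coarsest. The difference of two exact solutions is handed from each amplifier to the next one by a force that is the same for both solutions.

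Section~\ref{sec:visc} gives the consequences for \eqref{NS} and its discretizations, and Section~\ref{sec:sum} is a summary.

\section{Preliminaries and notation}\label{sec:prelim}

By scaling, the ball may be taken to have center zero and radius two. The $L^2$ norm is denoted by $\|\cdot\|_0$, the maximum norm by $\|\cdot\|_\infty$, and the Leray projector by $\Pi$. Norms refer to the space variables, except for $C^k_{t,x}$.

With cylindrical coordinates $(r,\theta,z)$, set
$$
x=(x_1,x_2)=\Bigl(z,\frac{r^2-1}2\Bigr),\qquad \kappa=\frac1{r^2},\qquad K=\Bigl[-\frac14,\frac14\Bigr]^2 .
$$
An axisymmetric solenoidal field is written as
$$
\bu=\bv+\frac\Gamma r\be_\theta,\qquad \bv=v_1\be_z+\frac{v_2}r\be_r,\qquad v=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi).
$$
Thus a bold letter denotes a field on $\Omega$, and the plain letter its planar representative. Let $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$, $D_t=\partial_t+v\cdot\nabla$, and
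$$
\zeta=\kappa\,\partial_1v_2-\partial_2v_1=\kappa\,\partial_1^2\psi+\partial_2^2\psi ,
$$
which is the azimuthal vorticity divided by $r$. The Biot--Savart law reads $\psi(x)=\int\cG(x,x')\zeta(x')\,dx'$. On $K\times K$ the kernel is a smooth function times the logarithm of the distance in the $(z,r)$ plane, plus a smooth function. The first factor equals $1/(2\pi)$ at $x=x'=0$. See, e.g., \cite{FS} for the kernel in ${\mathbb R}^3$; in the ball it differs by a smooth function. Consequently,
\begin{equation}\label{eq:green}
|\nabla^k_{x,x'}\cG|\le C_k|x-x'|^{-k}\ \ (k\ge1),\qquad |\nabla_x\partial_{x_1'}\cG|\ge1\ \text{ for $x\ne x'$ near }0 .
\end{equation}
For $\zeta$ supported in $K$ and $0<\alpha<1$, one has the Schauder estimate $\|\bv\|_{C^{1,\alpha}(\Omega)}\le C\|\zeta\|_{C^\alpha}$.

A \emph{flow} is a smooth time-dependent pair $U=(\psi,\Gamma)$ such that $\zeta$ and $\Gamma$ are supported in $K$, $\int\zeta\,dx=0$, and $\psi$ is given by the Biot--Savart law. Every smooth pair supported in $K$ is a flow. Its \emph{residual} is
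\begin{equation}\label{eq:res}
\cR(U)=(F,\phi)=\bigl(D_t\zeta-\kappa^2\partial_1\Gamma^2,\ D_t\Gamma\bigr).
\end{equation}
Since $\int F\,dx=0$, integration in each variable gives $f_1,f_2$, supported in $K$, linear in $F$ and bounded in $C^k_{t,x}$ by $C_k\|F\|_{C^k_{t,x}}$, with $\partial_1f_2-\partial_2f_1=F$. Then $\bu$ solves the Euler equations with the force
\begin{equation}\label{eq:force}
\bff=f_1\be_z+rf_2\be_r+\frac\phi r\be_\theta .
\end{equation}
Conversely, for smooth data the Euler equations have a unique local smooth solution, which inherits the axial symmetry. It can be continued as long as $\|\nabla\bu\|_\infty$ is bounded \cite{Temam,BKM,Ferrari}.

The size of an inert flow will be measured by
$$
\cN(U)=\|\zeta\|_{C^\alpha}+\|\Gamma^2\|_{C^{1,\alpha}} ,
$$
which does not control $\nabla\Gamma$. From $D_t\Gamma^2=2\Gamma\phi$, the Schauder estimate, and the usual H\"older estimates for transport equations, one gets
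\begin{equation}\label{eq:tame}
\cN(U(t))\le\cN(U(t'))+C\int_{t'}^t\left((1+\cN(U))^2+\|F\|_{C^\alpha}+\|\Gamma\phi\|_{C^{1,\alpha}}\right).
\end{equation}
The following elementary fact will also be used. If $\int\|\nabla v\|_\infty\,dt\le1$, then the $C^k_{t,x}$ norms of the particle map of $v$ and of its inverse are bounded by a polynomial in $\|v\|_{C^k_{t,x}}$ that depends only on $k$.

Let $s\ge4$ be fixed. Integers $J$, $a_1<a_2<a_3<a_4<b$, $k_*$, $P$ and $M$ will be chosen in this order, and a large number $\lambda_0$ will be chosen last. Set $\alpha=1/b$ and, for $n\ge0$,
\begin{gather*}
\lambda_{n+1}=\lambda_n^b,\qquad R_n=(\log\lambda_n)^2,\qquad \tau_n=\lambda_n^{-1},\\
\rho_n=\lambda_n^{-a_1},\qquad \sigma_n=\lambda_n^{a_2},\qquad G_n=\lambda_n^{a_3},\qquad \ell_n=\lambda_n^{-a_4}.
\end{gather*}
A wave of level $n$ will have frequency $\lambda_{n+1}$, radius $\ell_n$ and swirl gradient $G_n$. It is switched on in a disc of radius $\rho_n$, and its growth rate is then $\sigma_n$. Until the end of Section~\ref{sec:diff}, $T=1+3\tau_0$.

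Constants $C$ and $c$ do not depend on $\lambda_0$, on the level, or on the number of levels. The symbol $o(1)$ refers to $\lambda_0\to\infty$, with the same uniformity. In Section~\ref{sec:ref}, the exponent in a bound $\lambda_n^{O(1)}$ may depend on $s$, on the order of the derivatives, and on those $a_i$ that enter the quantity being estimated. It never depends on $b$ or $M$. Finally, $\chi$ is a fixed smooth function with $0\le\chi\le1$, supported in the open unit disc and equal to one for $|x|\le1/2$.

\section{The reference flows}\label{sec:ref}

\subsection{Pulses and the induction hypothesis}

Two kinds of smooth profiles $q$ are used at level $n$. Both satisfy $|q^{(k)}|\le C_kR_n^2$ and
\begin{equation}\label{eq:mom}
\int q(t)\,dt=\int t\,q(t)\,dt=0 .
\end{equation}
The \emph{trunk profile} is supported in $[0,R_n+1]$ and equals one on $[1,R_n]$. On $[R_n,R_n+1]$ it is a translate of a fixed function that is bounded by one and sufficiently close to $-1$ in $L^1$. Two bumps in $(0,1)$ enforce \eqref{eq:mom}.

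The \emph{leaf profile of length} $R'\in[0,R_n]$ increases from zero to one on $[0,1]$ in a fixed way, equals one on $[1,R'+2]$, and decreases to zero on $[R'+2,R'+3]$. It vanishes elsewhere, except for two bumps of height $O(R_n)$ on $[2R_n,2R_n+1]$ and $[3R_n,3R_n+1]$ that enforce \eqref{eq:mom}.

The trunk pulse starting at $t_n$ and a leaf pulse starting at $\bar t$ are, respectively,
\begin{equation}\label{eq:pulse}
g_n(t)=-\frac{\sigma_n^2}{2G_n\tau_n^2}\,q\bigl(\sigma_n(t-t_n)\bigr),\qquad
g(t)=-\frac{\sigma_n^2}{2G_n}\,q\bigl(\sigma_n(t-\bar t)\bigr).
\end{equation}
A pulse is said to last from the beginning to the end of its support. The trunk pulse lasts during $I_n=[t_n,t_n+(R_n+1)/\sigma_n]$.

Times $t_n$ and flows $U_n$ on $[0,T]$, supported in $|x|\le1/8$ and vanishing near $t=0$, will be constructed with the following properties.
\begin{itemize}
\item[(H1)] $\|U_n\|_{C^k_{t,x}}\le\lambda_{n+1}^{A_k}$ for all $k$, where $A_k$ depends only on $k$ and $s$. Moreover, $\|v_n\|_\infty\le C$.
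\item[(H2)] $\int_{I_n}\|\nabla v_n\|_\infty\,dt\le\tau_n^2$. After $I_n$ one has $\phi_n=0$, $\|\nabla(v_n-v_0)\|_\infty=o(1)$, and $\cN(U_n)+\|F_n\|_{C^\alpha}\le C$.
\item[(H3)] At time $t_n$ there is a point $y_n=o(1)$ at which $\Gamma_n=0$, $|\partial_1\Gamma_n|\le\tau_n^2G_n$ and $\partial_2\Gamma_n=(1+o(1))G_n$. During $I_n$, $\phi_n=g_n'$ on the particles that lie in the disc $B(y_n,\ell_n)$ at time $t_n$.
\end{itemize}
Here and in the rest of this section, the subscript of $v_n$ is the level.

Let $t_0=1$, $y_0=0$, and let $\varsigma(t)$ be smooth, zero near $t=0$ and one for $t\ge1/2$. Define
$$
\psi_0=\varsigma(t)\chi(8x)\frac{x_1^2}2,\qquad \Gamma_0=\varsigma(t)\Gamma_a+g_0(t)\Gamma_b,
$$
where $\Gamma_a$ and $\Gamma_b$ are transported by $v_0$ and equal $G_0x_2\chi(x/\ell_0)$ and $\chi(x/\rho_0)$ at $t=1$. Since $\|\Gamma_a^2\|_{C^{1,\alpha}}\le CG_0^2\ell_0^{1-\alpha}\le C$ for $a_4\ge4a_3$, the three properties hold for $n=0$. Near the origin, $v_0$ is the shear $(0,x_1)$ for $t\ge1/2$. Its role is to turn the wave fronts slowly.

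\subsection{The amplitude equations}

Let $U_{n-1}$ be given. The index $n$ is dropped from the parameters, and $\Lambda=\lambda^b=1/\varepsilon$. Take $a_1\ge A_2+2$. At time $t_{n-1}$, the gradient of $\Gamma_{n-1}$ then varies by at most one on $B(y_{n-1},\lambda\rho)\subset B(y_{n-1},\ell_{n-1})$. Hence the zero set of $\Gamma_{n-1}$ is there a curve through $y_{n-1}$. Choose $M+1$ points on it, in $B(y_{n-1},\lambda\rho/2)$ and at mutual distances at least $30\rho$. They are the \emph{sites} of level $n$. One is called the \emph{trunk}, and the others are the \emph{leaves}.

Fix a site $x^0$. For $t\ge t_{n-1}$, let the tube $\cT^\mu(t)$ be the image of $B(x^0,\mu\rho)$ under the particle map of $v_{n-1}$. By (H2), the gradient of this map is $I+o(1)$. So $\cT^\mu(t)$ lies between two discs of radii $(1\pm o(1))\mu\rho$ around the trajectory of $x^0$, the \emph{central trajectory}. Let $\chi_\rho$, $\chi_\ell$ and $S$ be transported by $v_{n-1}$, with the values
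$$
\chi\Bigl(\frac{x-x^0}\rho\Bigr),\qquad\chi\Bigl(\frac{x-x^0}\ell\Bigr),\qquad \beta\tau_{n-1}(x_1-x^0_1)+x_2-x^0_2
$$
at time $t_{n-1}$, where $\beta\in[1/2,1]$. Write $S_i=\partial_iS$ and $\mathsf m=\kappa S_1^2+S_2^2$.

Let $g$ be zero or a pulse of level $n$ that starts no earlier than $t_{n-1}+\tau_{n-1}/3$. Put $H=g\chi_\rho$, $\bar U=(\psi_{n-1},\bar\Gamma)=U_{n-1}+(0,H)$ and $\bar D=\partial_t+v_{n-1}\cdot\nabla$. The exponent in $\|H\|_{C^{s+1}_{t,x}}\le\lambda^{O(1)}/G$ does not involve $a_3$. Hence, for $a_3$ large,
\begin{equation}\label{eq:Hsmall}
\|H\|_{C^{s+1}_{t,x}}+\|\cR(\bar U)-\cR(U_{n-1})\|_{C^s_{t,x}}\le\lambda^{-1}.
\end{equation}
As in geometric optics \cite{LH}, the amplitudes of a short wave with phase $S$ on the flow $\bar U$ obey ordinary differential equations along the trajectories,
\begin{equation}\label{eq:amp}
\bar DY=2\kappa^2\bar\Gamma S_1Z,\qquad \bar DZ=-\frac{\{S,\bar\Gamma\}}{\mathsf m}\,Y .
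\end{equation}
Near the central trajectory, $\bar\Gamma-g_{n-1}-g$ is transported. Therefore $\bar\Gamma=g_{n-1}+g$ along this trajectory. Since the particle map preserves area, $\{S,\bar\Gamma\}$ is constant along it, with value $(\beta+o(1))\tau_{n-1}G_{n-1}$.

Set $t^\flat=t_{n-1}+1/\sigma_{n-1}$ and, for a number $\omega$,
$$
\cW(t)=\exp\bigl(\omega\min\{\sigma_{n-1}(t-t_{n-1})-R_{n-1},0\}\bigr).
$$

\begin{lema}\label{le:shoot}
There are $\beta\in[1/2,1]$ and $\omega\in[1/3,2]$ such that the following holds along the central trajectory. For $t^\flat\le t'\le t$ in $I_{n-1}$, the propagator of \eqref{eq:amp} is bounded by $\lambda^3\cW(t)/\cW(t')$. The solution that equals $(0,G)$ at the end of $I_{n-1}$ is bounded by $\lambda^3G\,\cW(t)$. Moreover, $|\nabla S-(0,1)|\le C\tau_{n-1}$ for $t\le t_{n-1}+3\tau_{n-1}$, and $S_1$ vanishes at some time in $t_{n-1}+[\tau_{n-1}/3,2\tau_{n-1}]$.
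\end{lema}

\begin{proof}
On $I_{n-1}$, (H2) gives $\nabla S=(\beta\tau_{n-1},1)+O(\tau_{n-1}^2)$, and $\kappa=1+o(1)$ varies by $O(\tau_{n-1})$. In the time variable $\sigma_{n-1}(t-t_{n-1})$ and with $V=-\{S,\bar\Gamma\}Y/\sigma_{n-1}$, system \eqref{eq:amp} becomes
$$
Z'=(1+O(\tau_{n-1}))V,\qquad V'=(1+O(\tau_{n-1}))\,\omega^2qZ,
$$
with a constant $\omega=\beta+o(1)$. Since $q=1$ on $[1,R_{n-1}]$ and $\tau_{n-1}R_{n-1}=o(1)$, the propagator for $(Z,V)$ is bounded by $C\cW(t)/\cW(t')$. For the same reason, the solution with value $(1,\omega)$ at time $1$ equals $e^{\omega(R_{n-1}-1)}((1,\omega)+o(1))$ at time $R_{n-1}$.

If $q=-1$ on a unit interval, the unperturbed system maps $(1,\omega)$ to a vector with second component $\omega(\cos\omega-\sin\omega)$. This is positive for $\omega=1/2$ and negative for $\omega=1$. Hence $V(R_{n-1}+1)$ changes sign between $\beta=1/2$ and $\beta=1$, and it vanishes for some $\beta$. The propagator over the last unit interval has a bounded inverse, so the final value of $|Z|$ is comparable to $e^{\omega R_{n-1}}$. The two bounds follow after normalizing, because $\lambda^{-1}\le|V/Y|\le\lambda$.

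After $I_{n-1}$, the gradient of $v_{n-1}$ is bounded, and $\bar DS_1=-\partial_1v_{n-1}\cdot\nabla S=-1+o(1)$ by (H2). This gives the last two statements.
\end{proof}

Let $t_n$ be the time at which $S_1$ vanishes on the central trajectory of the trunk. At the trunk, $g$ is always the trunk pulse $g_n$. Divide $[t_n+3\tau_n,t_n+4\tau_n]$ into $M$ equal intervals, the \emph{slots} of the leaves. A leaf is either \emph{inactive}, which means $g=0$, or \emph{activated}, which means that $g$ is a leaf pulse starting at the beginning of its slot. The pulse is much shorter than the slot. Since $t_{n+1}+4\tau_{n+1}<t_n+3\tau_n$, the slots of finer levels come first.

Extend the solution of Lemma~\ref{le:shoot} to $[t^\flat,T]$ and to all trajectories in the support of $\chi_\ell$, using the same value at $t^\flat$ on each of them.

\begin{lema}\label{le:amp}
If $a_2$, $a_3$, $a_4$ are chosen large enough, in this order, the following holds in the support of $\chi_\ell$. The propagator of \eqref{eq:amp} is bounded by $\lambda^{O(1)}\cW(t)/\cW(t')$ for $t^\flat\le t'\le t\le T$. After $I_{n-1}$ one has $|Z-G|\le\lambda^{-4}G$ and
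$$
|Y|\le\begin{cases}\lambda^{-4}&\text{before and after the pulse, or if $g=0$},\\
\lambda^{3}&\text{during a trunk pulse},\\
C\sigma\tau_{n-1}R&\text{during a leaf pulse}.\end{cases}
$$
\end{lema}

\begin{proof}
Consider first the central trajectory after $I_{n-1}$. There $\bar\Gamma=g$, $|g|\le\lambda^3\sigma^2/G\le\lambda^{-1}$ and $|\{S,\bar\Gamma\}/\mathsf m|\le\lambda$. So the system for $(\lambda Y,Z)$ has bounded coefficients. Integrating \eqref{eq:amp} gives successively $|Y|\le C\lambda^3\sigma^2$, $|Z-G|\le C\lambda^4\sigma^2$, and
$$
Y(t)=2G\int^t\kappa^2S_1\,g\,dt'+O(\lambda^7\sigma^4/G).
$$
During a trunk pulse $|S_1|\le CR/\sigma$, so the first term is $O(\lambda^2R^4)$. During a leaf pulse $|S_1|\le C\tau_{n-1}$ and $\int|q|\le CR$, so it is $O(\sigma\tau_{n-1}R)$. After a pulse, \eqref{eq:mom} and Taylor's formula bound it by
$$
C\lambda^3\sigma^2(R/\sigma)^3\max|\bar D^2(\kappa^2S_1)|\le\lambda^{O(1)}/\sigma ,
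$$
where the exponent depends only on the $A_k$. Choose $a_2$ so that this is at most $\lambda^{-5}$, and then $a_3\ge4a_2+12$.

On the other trajectories, the coefficients of \eqref{eq:amp} differ from the central ones by $\lambda^{O(1)}\ell$, with an exponent independent of $a_4$. For $a_4$ large, Duhamel's formula and Gronwall's lemma with the weight $\cW$ transfer the bound on the propagator. They also show that $(Y,Z)$ differs from its central value by at most $\lambda^{-5}$.
\end{proof}

\subsection{Construction of a wave}

\begin{lema}\label{le:wave}
For suitable $J$ and $A_k$, and for $b$ large, there is a smooth pair $U'=(\psi',\Gamma')$ with the following properties. It vanishes for $t\le t^\flat$, it is supported in the image of $B(x^0,2\ell)$, and its values up to any time depend only on the values of $g$ up to that time. For $k\le3$,
\begin{equation}\label{eq:lead}
\Bigl\|\psi'+\varepsilon^2\chi_\ell\frac Y{\mathsf m}\cos\frac S\varepsilon\Bigr\|_{C^k}\le\Lambda^{k-5/2},\qquad
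\Bigl\|\Gamma'-\varepsilon\chi_\ell Z\sin\frac S\varepsilon\Bigr\|_{C^k}\le\Lambda^{k-3/2}
\end{equation}
on $[t^\flat,T]$. Moreover,
\begin{equation}\label{eq:resinc}
\|\cR(\bar U+U')-\cR(\bar U)\|_{C^s_{t,x}}\le\lambda^{-1},
\end{equation}
and the second component of this difference is zero for $t\ge t_{n-1}+\tau_{n-1}/4$. The flow obtained by adding $(0,H)+U'$ to $U_{n-1}$ at all sites satisfies {\rm(H1)}.
\end{lema}

\begin{proof}
\emph{Step 1: expansion.} Look for $\psi'=\varepsilon^2\Psi(t,x,S/\varepsilon)$ and $\Gamma'=\varepsilon\mathsf Z(t,x,S/\varepsilon)$. The profiles are $2\pi$-periodic in their last variable $\varphi$, and $\Psi$ has mean zero. Put $\mathsf Y=\mathsf m\,\partial_\varphi\Psi$. The bracket of two functions of this form is
$$
\{f,g\}+\varepsilon^{-1}\bigl(\partial_\varphi f\,\{S,g\}+\partial_\varphi g\,\{f,S\}\bigr),
$$
where the brackets are taken at fixed $\varphi$. There is no term of order $\varepsilon^{-2}$. Since $\bar DS=0$, the two components of $\cR(\bar U+U')-\cR(\bar U)$ are
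$$
\partial_\varphi\bigl(\bar D\mathsf Y-2\kappa^2\bar\Gamma S_1\mathsf Z\bigr)+\varepsilon N_1,\qquad
\varepsilon\Bigl(\bar D\mathsf Z+\frac{\{S,\bar\Gamma\}}{\mathsf m}\mathsf Y+\varepsilon N_2\Bigr).
$$
Here $N_1$ and $N_2$ are polynomials in $\varepsilon$. Their coefficients are linear and quadratic differential expressions in $(\Psi,\mathsf Z)$, built from derivatives of $\bar U$, $S$ and $\kappa$.

Take $(\mathsf Y,\mathsf Z)=\sum_{i=0}^J\varepsilon^i(\mathsf Y_i,\mathsf Z_i)$ with $(\mathsf Y_0,\mathsf Z_0)=\chi_\ell(Y,Z)\sin\varphi$. For $i\ge1$, let $n_1,n_2$ be the coefficients of $\varepsilon^{i-1}$ in $N_1,N_2$. They involve only profiles of index less than $i$. Denote the mean in $\varphi$ by $\langle\cdot\rangle$ and the mean-free part by a tilde. Let $(\mathsf Y_i,\tilde{\mathsf Z}_i)$ solve \eqref{eq:amp} with the source $(-\partial_\varphi^{-1}\tilde n_1,-\tilde n_2)$, and let $\bar D\langle\mathsf Z_i\rangle=-\langle n_2\rangle$, with zero data at $t^\flat$.

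Consider the class of functions supported in the support of $\chi_\ell$ all of whose derivatives are bounded by $\lambda^{O(1)}\cW(t)$. It is closed under products because $\cW\le1$. It is closed under solving the above equations, by Lemma~\ref{le:amp}, the monotonicity of $\cW$, and differentiation in Lagrangian coordinates. Hence all profiles belong to it. Choose $b$ so large that, for derivatives of order at most $s+6$, the finitely many bounds $\lambda^{O(1)}$ that occur are at most $\Lambda^{1/4}$.

What remains of the residual consists of terms with a factor $\varepsilon^{J+1}$ and, in the first component only, of the means $\varepsilon^i\langle n_1\rangle$, $i\ge1$. The means do not oscillate, so their $C^s_{t,x}$ norm is at most $C\Lambda^{-3/4}$. Also, $\|U'\|_{C^k_{t,x}}\le\Lambda^k$ for $k\le s+5$.

\emph{Step 2: cut-off and mollification.} Multiply $U'$ by a function of $t$ that rises from zero to one on $[t^\flat,t^\flat+1/\sigma_{n-1}]$. On this interval $\cW\le e^{-(R_{n-1}-2)/3}\le\Lambda^{-J}$. Then, as in \cite{BDSV,AlBuCo}, mollify to avoid a loss of derivatives in the induction. The mollifier acts in $(t,x)$, has width $\Lambda^{-J}$ and uses only past times. The two operations change $U'$ by at most $C\Lambda^{s+5-J}$ in $C^{s+4}_{t,x}$, and afterwards
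\begin{equation}\label{eq:moll}
\|U'\|_{C^k_{t,x}}\le C_k\Lambda^{Jk}\quad\text{for all }k .
\end{equation}
For $J$ large, the first component of the change in the residual is now at most $\Lambda^{-1/2}$ in $C^s_{t,x}$. The second component, call it $\phi'$, is at most $\Lambda^{2s+10-J}$ in $C^{s+1}_{t,x}$. The bounds \eqref{eq:lead} hold with a factor $C\Lambda^{-1/4}$ to spare.

\emph{Step 3: exact transport.} Let $D_t$ be the material derivative of the new velocity $v$. By \eqref{eq:lead} and Lemma~\ref{le:amp}, $\int\|\nabla v\|_\infty\,dt=o(1)$ after $I_{n-1}$. Solve $D_t\Gamma''=-\phi'$ with zero data at $t_{n-1}+\tau_{n-1}/8$. Then $\Gamma''$ has the required support and $\|\Gamma''\|_{C^{s+1}_{t,x}}\le\Lambda^{C(s)-J}$. The exponent $C(s)$ is independent of $J$, since only the bounds $\|U'\|_{C^k_{t,x}}\le C\Lambda^k$, $k\le s+4$, enter. Multiply $\Gamma''$ by a function of $t$ that rises from zero to one on $t_{n-1}+[\tau_{n-1}/8,\tau_{n-1}/4]$, and add the result to $\Gamma'$. If $J$ is large in terms of $s$, then \eqref{eq:lead} and \eqref{eq:resinc} hold, and the second component vanishes as stated.

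\emph{Step 4: the bounds {\rm(H1)}.} The sites have disjoint tubes, and the increments of $\|v_n\|_\infty$ are summable. Summing \eqref{eq:moll} over the levels gives $\|\psi_n\|_{C^k_{t,x}}\le\Lambda^{B_k}$, with $B_k$ depending only on $k$ and $J$. Apart from the terms $H$, the new swirl is a combination, with time-dependent weights, of two functions. One is $\Gamma_{n-1}$ plus the waves of Step 2. The other is its value at time $t_{n-1}+\tau_{n-1}/8$, transported by the new velocity. Since $\sigma,\rho^{-1},\tau^{-1}\le\Lambda$, it follows that
$$
1+\|\Gamma_n\|_{C^k_{t,x}}\le\Lambda^{B_k'}\bigl(1+\|\Gamma_{n-1}\|_{C^k_{t,x}}\bigr),
$$
where $B'_k$ again depends only on $k$ and $J$. As $\lambda\le\Lambda^{1/2}$, every $A_k\ge2(B_k+B_k')+4$ that is admissible for $U_0$ is reproduced. In particular, the $A_k$ are fixed before $a_1,\dots,a_4$ and $b$.
\end{proof}

\subsection{Properties of the reference flows}

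Let $U_n$ be the flow of Lemma~\ref{le:wave} with all leaves inactive. The following estimates hold for activated leaves too. After $I_{n-1}$, $\Gamma_{n-1}$ vanishes on the central trajectory. So, for $a_4$ large, $|\Gamma_{n-1}|\le\lambda^{-4}/G$ on the support of $U'$. After $I_{n-1}$ and outside the pulse, \eqref{eq:lead} and Lemma~\ref{le:amp} then give
$$
\|\psi'\|_{C^{2+i}}+\|2\Gamma_{n-1}\Gamma'+\Gamma'^2\|_{C^{1+i}}\le C\lambda^{-4}\Lambda^i,\qquad i=0,1 .
$$
Since $\Lambda^\alpha=\lambda$, interpolation yields
\begin{equation}\label{eq:inert}
\|\psi'\|_{C^{2,\alpha}}+\|(\Gamma_{n-1}+\Gamma')^2-\Gamma_{n-1}^2\|_{C^{1,\alpha}}\le C\lambda^{-3}.
\end{equation}
These increments, and those in \eqref{eq:Hsmall} and \eqref{eq:resinc}, add up to $o(1)$ over all sites and levels. Also, $\int_{I_n}\|\nabla v_n\|_\infty\,dt\le C\lambda^3R/\sigma\le\tau^2$. This proves (H2).

Consider next a time after $I_{n-1}$ and no later than the start of the pulse, and take $a_3\ge A_1+3$. At the center of the site, $S=0$ and $|\Gamma_n|\le\Lambda^{-3/2}$. On the disc of radius $\Lambda^{-3/2}$ around the center,
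\begin{equation}\label{eq:grad}
\nabla\Gamma_n=G\bigl(\nabla S|_{\rm center}+O(\lambda^{-3})\bigr).
\end{equation}
Hence $\Gamma_n$ has a zero in this disc. For the trunk at time $t_n$ this gives the point $y_n$. Since $\phi_n=g_n'\chi_\rho$ during $I_n$, (H3) holds and the induction is complete.

The tubes $\cT^{10}$ of level $n+1$ lie in the tube $\cT^1$ of the trunk of level $n$. Therefore the tubes $\cT^{10}$ of all leaves of all levels are pairwise disjoint, and none of them meets a wave of finer level. Since $\cR$ is a local operator, the leaves can be activated independently.

Fix $N\ge1$ and number the leaves of levels $N,N-1,\dots,1$ by $j=1,\dots,NM$, in the order of their slots. Leaf $j$ has level $n(j)$ and tubes $\cT_j^\mu$, and its slot begins at $\bar t_j$. Let $t_*=\bar t_1$. A \emph{reference flow} is obtained from $U_N$ by activating any set of leaves, with any lengths. From now on, exponents $O(1)$ may depend on $b$ and on the other fixed integers. Collecting the above estimates, one obtains the following result.

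\begin{prop}\label{pr:ref}
Let $U$ be a reference flow and let $H$ be the sum of the terms $g\chi_\rho$ of its leaves.
\begin{itemize}
\item[i)] $\|\cR(U)\|_{C^s_{t,x}}$ and $\max_t\|\bu\|_{C^{1/2}}$ are bounded independently of $N$ and of the activations.
\item[ii)] On $[t_*,T]$, $\Gamma-H$ is transported, $\|\Gamma\|_\infty=o(1)$, $\|\nabla(\Gamma-H)^2\|_\infty\le C$, $\|v\|_\infty\le C$ and $\int\|\nabla v\|_\infty\,dt=o(1)$. During a pulse of level $n$, $\|\nabla v\|_\infty\le C\sigma_n\tau_{n-1}R_n$. Outside the pulses, $\phi=0$ and $\cN(U)+\|F\|_{C^\alpha}\le C$.
\item[iii)] Let $n=n(j)$ and $t\ge t_*$. The tubes $\cT^\mu_j$, $1\le\mu\le10$, and the function $\chi_\rho$ are transported by $v$. In $\cT_j^{10}$, all derivatives of $U$ are $\lambda_n^{O(1)}$ and $|\nabla\Gamma|\le CG_n$. Up to the end of slot $j$, also $|\partial_1\Gamma|\le C\tau_{n-1}G_n$ there. At each time before $\bar t_j$ there is a point, within distance $\ell_n$ of the center, at which $\Gamma=0$ and $\partial_2\Gamma=(1+o(1))G_n$.
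\item[iv)] Activating leaf $j$ changes the flow only in $\cT^1_j$ and for $t\ge\bar t_j$. The activations of lengths $R'$ and $R_n$ agree up to $\bar t_j+(R'+2)/\sigma_n$. At the end of the slot, the change of $\zeta$ in $C^\alpha$ and that of $\Gamma^2$ in $C^{1,\alpha}$ are at most $C\lambda_n^{-3}$.
\end{itemize}
\end{prop}

For the H\"older bound in i), note that the velocity of a wave is $O(\Lambda^{-3/4})$ and its gradient is $O(\Lambda^{1/4})$. The integral in ii) is at most $C\tau_0+CM\sum_n\tau_{n-1}R_n^2$.

\section{Amplification of the difference of two solutions}\label{sec:diff}

\subsection{The two solutions}

Let $Q_j=\exp(R_{n(j)})$. Then $Q_{j+1}\le Q_j\le Q_{j+1}^{b^2}$, and every fixed power of $\lambda_{n(j)}$ is $Q_j^{o(1)}$. Define
$$
\delta_{NM}=Q_{NM}^{-P},\qquad \delta_j=Q_{j+1}^{-1/4}\delta_{j+1},\qquad M=4b^2P .
$$
By the choice of $M$,
\begin{equation}\label{eq:delta}
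\delta_j\le Q_j^{-P}\quad\text{for all }j .
\end{equation}
The last value $\delta_{NM}=\exp(-PR_1)$ does not depend on $N$.

The first solution $U^+$ is a reference flow with leaf $1$ inactive, to whose swirl finitely many \emph{probes} are added. A probe is a smooth function supported in some tube $\cT^3_i$, between $t_*$ and the end of slot $i$, whose $C^6$ norm is at most $1/G_{n(i)}$. Different probes act at different times. From now on $H$ includes the probes, and $\Gamma^\circ=\Gamma^+-H$. Thus $\Gamma^\circ$ is transported by $v^+$ for $t\ge t_*$, and $\|H\|_{C^2}\le1$.

The second solution differs from the first one by a short initial disturbance. Let $\lambda=\lambda_N$. Let $\mathcal X_N$ be spanned by $\lceil\lambda\rceil$ translates of $\chi(\lambda^2x/\rho_N)$ with disjoint supports in the disc of radius $\rho_N/2$ around the center of leaf $1$ at time $t_*$. Let $\gamma_0\in\mathcal X_N$ be arbitrary with $\|\gamma_0\|_0=1$. Fix a smooth $\mathsf k\ge0$ with support in $(0,1)$ and integral one. Then $U^-$ is the solution of the Euler equations, starting from rest, with
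\begin{equation}\label{eq:trigger}
\cR(U^-)=\cR(U^+)+\Bigl(0,\ \frac{\delta_1}\Delta\,\mathsf k\Bigl(\frac{t-t_*+\Delta}\Delta\Bigr)\gamma_0\Bigr).
\end{equation}
Here $\Delta$ is a fixed, sufficiently negative power of $\lambda$. The two forces coincide for $t\ge t_*$. Write
$$
w=v^--v^+,\qquad\varpi=\zeta^--\zeta^+,\qquad\gamma=\Gamma^--\Gamma^+,\qquad\vartheta=\gamma\,(2\Gamma^\circ+\gamma),
$$
and $E=\|\bw\|_0+\|\vartheta\|_0$.

All derivatives of $U^+$ and $\gamma_0$ are $\lambda^{O(1)}$. The standard $H^k$ energy estimate for the difference of two solutions on $[t_*-\Delta,t_*]$ therefore gives existence of $U^-$ and $\|\bu^--\bu^+\|_{H^{k_*+4}}\le\lambda^{O(1)}\delta_1$, with an exponent independent of $\Delta$. Integrating the equation, $\bu^--\bu^+$ equals $\delta_1\gamma_0\be_\theta/r$ at time $t_*$, up to $\Delta\lambda^{O(1)}\delta_1$ in $L^2$. Hence, at time $t_*$,
\begin{equation}\label{eq:start}
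\begin{gathered}
E\le\delta_1,\qquad \delta_1/2\le\|\gamma\|_{L^2(\cT_1^1)}\le\|\gamma\|_0\le2\delta_1,\\
\|(w,\gamma)\|_{C^{k_*+2}(K)}\le\lambda^{O(1)}\delta_1\le\delta_2 .
\end{gathered}
\end{equation}
For $t\ge t_*$, with $D^\pm=\partial_t+v^\pm\cdot\nabla$, the difference satisfies
\begin{equation}\label{eq:diff}
\begin{split}
D^-\varpi&=-w\cdot\nabla\zeta^++\kappa^2\partial_1(\vartheta+2H\gamma),\\
D^-\vartheta&=-w\cdot\nabla(\Gamma^\circ)^2-2(\Gamma^\circ+\gamma)\,w\cdot\nabla H,\\
D^-\gamma&=-w\cdot\nabla\Gamma^+ .
\end{split}
\end{equation}

The growth rate at leaf $i$ is described by a step function $\mathfrak s_i(t)$. If the leaf is activated with length $R'$, it equals $\sigma$ on $\bar t_i+[0,(R'+3)/\sigma]$ and $C\sigma\sqrt R$ during the two bumps. At all other times it equals one. Here $\sigma$, $R$ and $G$ are the parameters of the leaf. Then
\begin{equation}\label{eq:rate}
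G|H|\le\mathfrak s_i^2\ \text{ in }\cT_i^{10},\qquad\int_{t_*}^T\mathfrak s_i\,dt\le2R,\qquad\int_{\bar t_i+R'/\sigma}^T\mathfrak s_i\,dt\le C\log\lambda_{n(i)} .
\end{equation}

\subsection{A priori bounds}

\begin{lema}\label{le:apriori}
Let $k_*\ge4$ be given and let $P$ be large. Assume that $U^-$ exists on $[0,t')$ and that on $[t_*,t')$, for every $i$,
\begin{equation}\label{eq:small}
E\le Q_i^{-P/2}\quad\text{up to the end of slot }i .
\end{equation}
Then
\begin{equation}\label{eq:glob}
\|\bw\|_{C^{1,\alpha}}+\|\vartheta\|_{C^{1,\alpha}}\le C\quad\text{on }[t_*,t'),
\end{equation}
and $U^-$ extends smoothly to $t'$. Up to the end of slot $i$,
\begin{equation}\label{eq:loc}
\|(w,\gamma)(t)\|_{C^k(\cT_i^3)}\le Q_i^{C_0}\Bigl(\delta_i+\max_{[t_*,t]}E\Bigr)
\end{equation}
holds for $k=4$. It holds for $k=k_*$ as long as the probes that have acted in $\cT^3_i$ are bounded by one in $C^{k_*+2}$. The constant $C_0$ depends neither on $k_*$ nor on $P$.
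\end{lema}

\begin{proof}
By a continuity argument one may assume $\|\bw\|_{C^{1,\alpha}}\le C_*$, provided that \eqref{eq:glob} is then obtained, for $\lambda_0$ large, with a constant independent of $C_*$. Under this assumption $\int\|\nabla v^-\|_\infty\,dt=o(1)$, and $\zeta^-$ and $\Gamma^-$ stay supported in $K$.

\emph{Step 1: the local bound.} Fix $i$, use the parameters of leaf $i$, and consider times up to the end of its slot. Interpolation gives $\|\bw\|_{C^1}\le CE^{\alpha/3}\le Q_i^{-1}$. So particles of $v^-$ and $v^+$ that start together stay much closer than $\rho$. Choose finitely many cut-offs that are transported by $v^-$, supported in $\cT_i^9$, equal to one on $\cT_i^4$, and have gradients $\lambda^{O(1)}$. Each one is to be supported where the preceding one equals one. From $D^-(\Gamma^--H)=-w\cdot\nabla H$ one obtains on their supports
\begin{equation}\label{eq:gm}
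|\nabla\Gamma^-|\le CG,\qquad|\nabla(\Gamma^--H)^2|\le C .
\end{equation}
Put $\mathcal E(t)=\exp\bigl(C_1\int_{t_*}^t\mathfrak s_i\bigr)\bigl(\delta_i+\max_{[t_*,t]}E\bigr)$. It will be shown that, for a constant $C_1$ independent of the order, the $W^{l,\mathsf q}$ norms of $(w,\vartheta,\gamma)$ are at most $\lambda^{O(1)}\mathcal E$. This is done for
$$
(l,\mathsf q)=(0,2),\ (1,2),\ (0,4),\ (1,4),\ (2,4),\ \dots,\ (k+1,4),
$$
each time on the set where the next cut-off $\tilde\chi$ equals one. The case $(0,2)$ follows from \eqref{eq:start} and the last equation in \eqref{eq:diff}. The case $(0,4)$ follows from $(1,2)$ by Sobolev's embedding.

For $l\ge1$, let $\mathsf a$, $\mathsf b$, $\mathsf c$ be the largest $L^{\mathsf q}$ norms of $\tilde\chi\partial^{l-1}\varpi$, $\tilde\chi\partial^l\vartheta$, $\tilde\chi\partial^l\gamma$, over all partial derivatives of the indicated order. Apply the Calder\'on--Zygmund inequality for curl and divergence to each field $\tilde\chi\partial^{l-1}w$. Since $\kappa=1+o(1)$, this gives
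$$
\|\tilde\chi\partial^lw\|_{L^{\mathsf q}}\le C\mathsf a+\lambda^{O(1)}\mathcal E,
$$
with $C$ independent of $l$. Now differentiate \eqref{eq:diff} and multiply by $\tilde\chi$, which commutes with $D^-$. Four kinds of terms arise.
\begin{itemize}
\item Terms of top order with coefficients independent of $l$. These are $\kappa^2\partial^l\vartheta$ and $2\kappa^2H\partial^l\gamma$ in the first equation, $\partial^lw$ times a function that is bounded by \eqref{eq:gm} in the second, and $\partial^lw\cdot\nabla\Gamma^-$ in the third.
\item Commutator terms bounded by $C_l\|\nabla v^-\|_\infty$ times the quantity that is being estimated.
\item Linear terms of lower order, bounded by $\lambda^{O(1)}\mathcal E$.
\item The remaining quadratic terms, with coefficients $\lambda^{O(1)}$. Either one factor is $w$, which is at most $Q_i^{-1}$, or $\mathsf q=4$ and both factors $f_1,f_2$ are derivatives of $(w,\vartheta,\gamma)$ of order less than $l$. In the second case $\|\tilde\chi f_1f_2\|_{L^4}\le C\|\nabla(\tilde\chi f_1)\|_{L^4}\,\lambda^{O(1)}\mathcal E$, and $\mathcal E\le Q_i^{-1}$ by \eqref{eq:delta}, \eqref{eq:rate} and \eqref{eq:small}.
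\end{itemize}
By \eqref{eq:rate}, the quantity $\mathsf y=\mathsf a+\mathsf b+\mathfrak s_i\mathsf c/G$ therefore satisfies
$$
\mathsf y'\le\bigl(C_1\mathfrak s_i+C_l\|\nabla v^-\|_\infty\bigr)\mathsf y+\lambda^{O(1)}\mathcal E
$$
between the jumps of $\mathfrak s_i$. Each of the at most six jumps costs a factor $\lambda^{O(1)}$. The initial value is at most $\lambda^{O(1)}\delta_i$ by \eqref{eq:start}. Gronwall's lemma gives $\mathsf y\le\lambda^{O(1)}\mathcal E$, which completes the induction. Sobolev's embedding and \eqref{eq:rate} give \eqref{eq:loc} with $C_0=2C_1+1$.

\emph{Step 2: the global bound.} At time $t$, let $U^{\rm ref}$ be the reference flow that contains only those activations of $U^+$ whose slots have ended. Set $\hat U=U^{\rm ref}+U^--U^+$. The residual is local and quadratic, and $\cR(U^-)=\cR(U^+)$. Hence $\cR(\hat U)-\cR(U^{\rm ref})$ is bilinear in $U^+-U^{\rm ref}$ and $(w,\gamma)$. The first factor is supported in at most two tubes $\cT_i^3$ whose slots have not ended. By Step 1 and Proposition~\ref{pr:ref}, the residual $(\hat F,\hat\phi)$ of $\hat U$ satisfies
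$$
\|\hat F\|_{C^\alpha}+\|\hat\Gamma\hat\phi\|_{C^{1,\alpha}}\le C .
$$
At the end of slot $i$, $\cN(\hat U)$ jumps by at most $C\lambda_{n(i)}^{-3}$, by Proposition~\ref{pr:ref} iv) and Step 1. These jumps add up to $o(1)$. Since $T-t_*=o(1)$, \eqref{eq:tame} gives $\cN(\hat U)\le C$ with $C$ independent of $C_*$.

Now $\varpi=\hat\zeta-\zeta^{\rm ref}$ and $\vartheta=\hat\Gamma^2-(\Gamma^{\rm ref})^2+2\gamma(\Gamma^\circ-\Gamma^{\rm ref})$, and the last term is small by Step 1. This proves \eqref{eq:glob}. Finally, $\nabla\bv^-$ is bounded, hence so is $\nabla\Gamma^-$ for each fixed $N$, and $U^-$ can be continued.
\end{proof}

\subsection{Transfer to the next leaf}

The activations and probes are chosen by induction. The hypothesis is the following.
\begin{itemize}
\item[(S$_j$)] There is a time $t_j^*$ in slot $j$ such that $U^+$ has been chosen up to $t_j^*$, and $U^-$ exists up to this time. On $[t_*,t_j^*]$, \eqref{eq:small} holds and $E\le\delta_j$. Moreover,
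$$
\|\gamma(t_j^*)\|_{L^2(\cT_j^1)}\ge\delta_j/2 .
$$
The probes that have acted in $\cT_j^3$ are bounded by one in $C^{k_*+2}$. If $j\ge2$, leaf $j$ is activated with length $\sigma_{n(j)}(t_j^*-\bar t_j)$.
\end{itemize}
By \eqref{eq:start}, (S$_1$) holds with $t_1^*=t_*$. Assume (S$_j$) with $j<NM$. Write $\delta=\delta_j$, $t^*=t_j^*$ and $\gamma^*=\gamma(t^*)$. The letters $n$, $\lambda$, $\sigma$, $G$, $R$, $Q$ and $\bar t$ now refer to leaf $j+1$. Set
$$
\epsilon=\frac1{100(s+3)},\qquad\eta=Q^{-4\epsilon},\qquad\iota=\eta^{s+3},\qquad t''=t^*+2\eta,\qquad\varrho=\lambda^{-p},
$$
where $p$ is a large fixed integer.

From $D^+\gamma=-w\cdot\nabla\Gamma^-$, \eqref{eq:start} and \eqref{eq:gm}, the $L^2$ norm of $\gamma^*$ on $\cT_j^3\cup\cT_{j+1}^3$ is at most $\lambda^{O(1)}\delta$. By \eqref{eq:loc}, its $C^{k_*}$ norm on $\cT_j^3$ is at most $2Q^{b^2C_0}\delta$. Since $C_0$ does not depend on $k_*$, one can fix $k_*$ so large that interpolation gives
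\begin{equation}\label{eq:freq}
\|\gamma^*\|_{C^{s+6}}\le Q^\epsilon\delta
\end{equation}
on the disc of radius $5\rho_{n(j)}/2$ around the center of leaf $j$. In other words, the difference has not escaped to frequencies that a smooth force cannot reach.

Let $\chi_*$ be a cut-off that equals one on $\cT_j^1(t^*)$ and is supported in the concentric disc of radius $2\rho_{n(j)}$. Let $y$ be the point of leaf $j+1$ given by Proposition~\ref{pr:ref} iii) at time $t^*$. For $\xi=(1,\pm1)/\sqrt2$ define
$$
\mathcal K(x')=-2\kappa(x')^2\,\xi\cdot\nabla_x^\perp\partial_{x_1'}\cG(y,x').
$$
By \eqref{eq:green}, the sign can be chosen so that $\int\chi_*\mathcal K^2\gamma^{*2}\ge\frac12\int\chi_*\gamma^{*2}\ge\delta^2/8$. Put
$$
H_1=\frac{Q^{-2\epsilon}}\delta\,\chi_*\mathcal K\gamma^*,\qquad
H_2=\varrho^2\chi\Bigl(\frac{x-y}\varrho\Bigr)\sin\frac{\xi\cdot x}{\varrho^2},
$$
and $\mathsf k_1(t)=\eta^{s+2}\mathsf k((t-t^*)/\eta)$, $\mathsf k_2(t)=\mathsf k_1(t-\eta)$. Both $\mathsf k_1$ and $\mathsf k_2$ have integral $\iota$. By \eqref{eq:freq}, $\|H_1\|_{C^{s+6}}\le1$. So $\mathsf k_1H_1$ and $\mathsf k_2H_2$ are probes, the second one is bounded by one in $C^{k_*+2}$, and each changes $\cR(U^+)$ by at most $\eta^{1/2}$ in $C^s_{t,x}$. The first probe converts $\gamma^*$ into a velocity difference at leaf $j+1$. The second one converts this velocity difference into an unstable wave.

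Four continuations of $U^+$ are compared. In all of them leaf $j+1$ is activated with the full length $R$. The continuation $(i_1,i_2)\in\{0,1\}^2$ contains in addition the probes $i_1\mathsf k_1H_1$ and $i_2\mathsf k_2H_2$. For each of them, the linearization of \eqref{eq:diff} is
\begin{equation}\label{eq:lin}
\begin{split}
\partial_t\bw+\Pi\bigl((\bv^+\cdot\nabla)\bw+(\bw\cdot\nabla)\bv^+\bigr)&=\Pi\bigl(r^{-3}(\vartheta+2H\gamma)\be_r\bigr),\\
D^+\vartheta&=-w\cdot\bigl(\nabla(\Gamma^\circ)^2+2\Gamma^\circ\nabla H\bigr),\\
D^+\gamma&=-w\cdot\nabla(\Gamma^\circ+H)\quad\text{in }\cT_j^3\cup\cT_{j+1}^3 .
\end{split}
\end{equation}
From $t^*$ to the end of slot $j+1$, $H$ is supported in these two tubes. So \eqref{eq:lin} is a closed system for $d=(\bw,\vartheta,\gamma)$, with the norm
$$
\tn d=\|\bw\|_0+\|\vartheta\|_0+\|\gamma\|_{L^2(\cT_j^3\cup\cT_{j+1}^3)} .
$$
Only $H$ depends on $(i_1,i_2)$. Let $d^{i_1i_2}$ be the solution of \eqref{eq:lin} that agrees with the true difference at $t^*$.

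\begin{lema}\label{le:lin}
The propagator of \eqref{eq:lin} is bounded by $\lambda^{O(1)}$ on $[t^*,\bar t]$, with an exponent independent of $p$, and by $Q^C$ up to the end of slot $j+1$. If $P$ is large, then for each continuation $U^-$ exists and \eqref{eq:small} holds up to the end of this slot, and the true difference is within $Q^{-1}\delta$ of $d^{i_1i_2}$ in the norm $\tn\cdot$.
\end{lema}

\begin{proof}
The $L^2$ energy estimates for \eqref{eq:lin} are
\begin{equation}\label{eq:energy}
E'\le C(1+\|\nabla v^+\|_\infty)E+C\|H\gamma\|_0,\qquad\frac d{dt}\|\gamma\|_{L^2(\cT_i^3)}\le CG_{n(i)}E,
\end{equation}
for $i=j,j+1$. Hence $E+\sum_i\mathfrak s_i\|\gamma\|_{L^2(\cT_i^3)}/G_{n(i)}$ grows at most at the rate $C(\mathfrak s_j+\mathfrak s_{j+1}+\|\nabla v^+\|_\infty)$, apart from a bounded number of jumps by factors $\lambda^{O(1)}$. The two bounds now follow from \eqref{eq:rate} and (S$_j$).

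As long as \eqref{eq:small} holds, the true difference also satisfies \eqref{eq:energy}, by \eqref{eq:diff} and \eqref{eq:gm}. So its norm is at most $Q^C\delta\le Q_j^{C-P}$, with $C$ independent of $P$. This improves \eqref{eq:small} for $i\ge j$, and Lemma~\ref{le:apriori} gives existence.

The terms omitted in \eqref{eq:lin} are $(\bw\cdot\nabla)\bw$, $w\cdot\nabla\vartheta$, $2\gamma\,w\cdot\nabla H$ and, in the two tubes, $w\cdot\nabla\gamma$. Interpolation with \eqref{eq:glob} gives $\|\bw\|_{C^1}+\|\vartheta\|_{C^1}\le CE^{\alpha/3}$. Together with \eqref{eq:loc}, this bounds the omitted terms by $Q_j^{C-P\alpha/3}\delta$ in $L^2$. Duhamel's formula concludes the proof for $P$ large.
\end{proof}

Nothing is known about the shape of the individual solutions $d^{i_1i_2}$. Their mixed difference
$$
d^\sharp=d^{11}-d^{01}-d^{10}+d^{00},
$$
however, can be computed.

\begin{lema}\label{le:seed}
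There is a multiple $\gamma_s$ of $\chi((x-y)/\varrho)\cos(\xi\cdot x/\varrho^2)$ such that
$$
\|\gamma_s\|_0\ge Q^{-1/10}\delta,\qquad\tn{d^\sharp(t'')-(0,0,\gamma_s)}\le\lambda^{O(1)}\varrho\,\|\gamma_s\|_0,
$$
with an exponent independent of $p$.
\end{lema}

\begin{proof}
The terms of \eqref{eq:lin} that contain $H$ are
$$
\mathcal B(H)d=\bigl(2\Pi(r^{-3}H\gamma\be_r),\ -2\Gamma^\circ w\cdot\nabla H,\ -w\cdot\nabla H\bigr).
$$
The following observation is used twice. Let $d$ solve \eqref{eq:lin} on $[t^*,t'']$ with zero data and a source $\mathsf k_i(t)\mathcal S(t)$, where $\tn{\mathcal S}\le A$. Then $\tn d\le\lambda^{O(1)}\iota A$. Suppose also that, on the support of $\mathsf k_i$, one component of $\mathcal S$ is within $A'$ in $L^2$ of a fixed function $\mathcal S_0$. Then the same component of $d(t)$ equals $(\int^t\mathsf k_i)\,\mathcal S_0$ up to an $L^2$ error
\begin{equation}\label{eq:short}
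\lambda^{O(1)}\iota\,\bigl(A'+\eta\|\mathcal S_0\|_{H^1}+\eta A\bigr).
\end{equation}
This follows by subtracting $(\int^t\mathsf k_i)\,\mathcal S_0$ and applying the energy estimate to the equation for this component alone.

Let $\mathsf e$ denote any quantity of size $\eta Q^{\epsilon+o(1)}\delta=Q^{-3\epsilon+o(1)}\delta$. For $i=0,1$, the difference $d^i=d^{1i}-d^{0i}$ solves system $(0,i)$ with the source $\mathsf k_1\mathcal B(H_1)d^{1i}$. Integration along trajectories and \eqref{eq:freq} show that the last component of $d^{1i}$ is within $\mathsf e$ of $\gamma^*$ on the support of $H_1$. Put $\bw_*=2\Pi(r^{-3}H_1\gamma^*\be_r)$, so that $\|\bw_*\|_{H^1}\le CQ^\epsilon\delta$. By \eqref{eq:short}, the velocity of $d^i$ is $\iota\bw_*+O(\iota\mathsf e)$ on $[t^*+\eta,t'']$. Its last component is $O(\iota\mathsf e)$ in $\cT_{j+1}^3$, where the source vanishes.

Next, $d^\sharp=d^1-d^0$ solves system $(0,0)$ with the source $\mathsf k_2\mathcal B(H_2)d^1$. Applying \eqref{eq:short} to each component gives
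\begin{equation}\label{eq:mixed}
d^\sharp(t'')=-\iota^2\bigl(0,\ 2\Gamma^\circ(t^*)\,w_*\cdot\nabla H_2,\ w_*\cdot\nabla H_2\bigr)+O(\iota^2\mathsf e).
\end{equation}
The field $w_*$ is given by the Biot--Savart law with $\zeta=2\kappa^2\partial_1(H_1\gamma^*)$. Therefore
$$
\xi\cdot w_*(y)=\int\mathcal KH_1\gamma^*\ge\frac{Q^{-2\epsilon}}{2\delta}\int\chi_*\gamma^{*2}\ge\frac18Q^{-2\epsilon}\delta .
$$
The two leaves are at distance at least $\rho_n$. So \eqref{eq:green} also gives
$$
\|w_*\|_{C^1(B(y,\varrho))}\le\lambda^{O(1)}\frac{Q^{-2\epsilon}}\delta\int\chi_*\gamma^{*2}\le\lambda^{O(1)}\,\xi\cdot w_*(y),
$$
with an exponent independent of $p$. Moreover, $|\Gamma^\circ(t^*)|\le CG\varrho$ on $B(y,\varrho)$. The second claim now follows from \eqref{eq:mixed}, with
$$
\gamma_s=-\iota^2\bigl(\xi\cdot w_*(y)\bigr)\chi\Bigl(\frac{x-y}\varrho\Bigr)\cos\frac{\xi\cdot x}{\varrho^2}.
$$
The first one holds because $\iota^2=Q^{-8/100}$ and $2\epsilon<1/100$.
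\end{proof}

\subsection{Growth in an activated leaf}

\begin{lema}\label{le:growth}
If $p$ is large, then at time $\bar t+R/\sigma$
$$
\|\bw^\sharp\|_0+\|\vartheta^\sharp\|_0+\|\gamma^\sharp\|_{L^2(\cT_{j+1}^1)}\ge Q^{1/3}\delta .
$$
\end{lema}

\begin{proof}
After $t''$, $d^\sharp$ solves \eqref{eq:lin} without sources. Let $X$ be the particle map of $\bv^+$ in $\Omega$, starting at $t''$, and let $\epsilon_*=\tau_{n-1}^{1/2}$. By Proposition~\ref{pr:ref} ii), $X$ is within $\epsilon_*$ of the identity in $C^1$ up to the end of slot $j+1$, and $\|\nabla\bv^+\|_\infty\le\epsilon_*\sigma$ during this slot. Note that $\epsilon_*R=o(1)$. Define
$$
\bW=(\nabla X)^{-1}\bw^\sharp\circ X,\qquad
B=-\frac\sigma G\,r^{-3}\chi_\rho\,(\gamma^\sharp\circ X),\qquad
a=\frac{\chi_\rho\,\partial_2\Gamma^\circ}{r^2G},
$$
where $\chi_\rho$ belongs to leaf $j+1$, and $\chi_\rho$ and $\Gamma^\circ$ are taken at time $t''$. The field $\bW$ is solenoidal and tangent to the boundary. Set $\cZ=\|\bW\|_0+\|B\|_0+\|\vartheta^\sharp\|_0$, with all norms taken in $\Omega$.

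\emph{Step 1: the waiting time.} On $[t'',\bar t]$, $H$ vanishes in $\cT_{j+1}^3$. So $\bw^\sharp$, $\vartheta^\sharp$ and the restriction of $\gamma^\sharp$ to $\cT_j^3$ form a closed system. By Lemmas~\ref{le:lin} and~\ref{le:seed} they stay below $\lambda^{O(1)}\varrho\|\gamma_s\|_0$. Then $\gamma^\sharp\circ X$ changes in leaf $j+1$ by at most $\lambda^{O(1)}\varrho\|\gamma_s\|_0$ as well. Let $B_0=-\sigma\gamma_s/G$. For $p$ large, at time $\bar t$,
\begin{equation}\label{eq:init}
\|\bW\|_0+\|\vartheta^\sharp\|_0+\|B-B_0\|_0=o(1)\|B_0\|_0,\qquad\|B_0\|_0\ge Q^{-1/9}\delta .
\end{equation}
By Proposition~\ref{pr:ref} iii), $|a|\le C$, and $a=1+o(1)$ on the support of $B_0$.

\emph{Step 2: reduction to a self-adjoint problem.} Compose the first equation of \eqref{eq:lin}, written with a pressure, with $X$. Multiply it by $(\nabla X)^T$ and apply $\Pi$. The pressure drops out, and $\partial_t\bW$ is multiplied by $\Pi(\nabla X)^T\nabla X=I+O(\epsilon_*)$. The last equation becomes $\partial_t(\gamma^\sharp\circ X)=-\bW\cdot\nabla(\Gamma^\circ+g\chi_\rho)$, where $|\partial_1\Gamma^\circ|+|g\nabla\chi_\rho|\le\epsilon_*G$. In the time variable $\sigma(t-\bar t)\in[0,R]$, again called $t$, one obtains
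$$
\bW'=q\,\Pi(B\be_r)+O(\epsilon_*\cZ),\qquad B'=a\,\bW\cdot\be_r+O(\epsilon_*\cZ),\qquad\|\vartheta^\sharp\|_0'=O(\epsilon_*\cZ).
$$
Let $\bV=\Pi(B\be_r)$ and $A\bW=\Pi\bigl(a(\bW\cdot\be_r)\be_r\bigr)$. The operator $A$ is bounded and self-adjoint on the range of $\Pi$, and
\begin{equation}\label{eq:sa}
\bW'=q\bV+O(\epsilon_*\cZ),\qquad\bV'=A\bW+O(\epsilon_*\cZ).
\end{equation}

\emph{Step 3: the wave is unstable.} Split $B_0\be_r$ into its parts parallel and orthogonal to $\xi_1\be_z+\xi_2\be_r$. The wavelength $\varrho^2$ is much smaller than the radius $\varrho$, and $r=1+o(1)$. So these parts are, up to relative errors $o(1)$, a gradient and a compactly supported solenoidal field. Both directions form an angle of $\pi/4$ with the line spanned by $\be_r$. Hence
$$
\|\bV(0)\|_0^2=\Bigl(\frac12+o(1)\Bigr)\|B_0\|_0^2,\qquad(A\bV(0),\bV(0))=\Bigl(\frac14+o(1)\Bigr)\|B_0\|_0^2 .
$$
Let $\mathsf P$ be the spectral projection of $A$ onto $[1/4,\infty)$. From $(A\bV,\bV)\le\frac14\|\bV\|_0^2+\|A\|\,\|\mathsf P\bV\|_0^2$ it follows that $\|\mathsf P\bV(0)\|_0\ge c\|B_0\|_0$.

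Put $\bp_\pm=\mathsf P\bV\pm A^{1/2}\mathsf P\bW$. On $[0,1]$ one has $q\ge0$. Without error terms and with $\bW(0)=0$, the spectral theorem would give $\bV(1)=c_1(A)\bV(0)$ and $\bW(1)=c_2(A)\bV(0)$, where $c_1\ge1$ and $c_2\ge0$ on $[0,\infty)$. By \eqref{eq:init}, the errors are $o(1)\|B_0\|_0$. Thus
$$
\|\bp_+(1)\|_0\ge c\|B_0\|_0,\qquad\cZ(1)\le C\|B_0\|_0 .
$$

\emph{Step 4: growth.} On $[1,R]$ one has $q=1$. Let $\cZ^*$ and $p^*$ be the maxima over this interval of $e^{-t/2}\cZ$ and $e^{-t/2}\|\bp_+\|_0$. In \eqref{eq:sa} without errors, $\bp_-$ decays, and the propagator for $(I-\mathsf P)(\bW,\bV)$ over a time $t$ is bounded by $Ce^{t/2}$. The field $\mathsf P\bW$ is recovered from $\bp_\pm$, and $B$ is recovered from $\bW$ by integration. Duhamel's formula therefore gives
$$
\cZ^*\le C\bigl(\|B_0\|_0+p^*+\epsilon_*R\,\cZ^*\bigr),\qquad\text{so that}\qquad\cZ^*\le Cp^* .
$$
On the other hand, $\|\bp_+\|_0'\ge\frac12\|\bp_+\|_0-C\epsilon_*\cZ$. Integrating from the time at which $p^*$ is attained, one finds
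$$
e^{-R/2}\|\bp_+(R)\|_0\ge p^*-C\epsilon_*R\,\cZ^*\ge\frac{p^*}2\ge c\|B_0\|_0 .
$$
Hence $\cZ(R)\ge cQ^{1/2-1/9}\delta$. Since $\sigma\le G$ and $\chi_\rho$ is supported in $\cT^1_{j+1}$, the claim follows.
\end{proof}

The induction can now be closed. By Lemma~\ref{le:lin}, in all four continuations the true difference has norm at most $Q^{o(1)}\delta$ on $[t^*,\bar t]$. This is much smaller than $\delta_{j+1}=Q^{1/4}\delta$. After $\bar t$, as long as $\|\gamma\|_{L^2(\cT^1_{j+1})}\le\delta_{j+1}$, the first inequality in \eqref{eq:energy} gives
$$
E\le Q^{o(1)}\delta+o(1)\,\delta_{j+1}\le\delta_{j+1}.
$$
Suppose that $\|\gamma\|_{L^2(\cT^1_{j+1})}$ stayed below $\delta_{j+1}$ on $[\bar t,\bar t+R/\sigma]$ in all four continuations. By Lemma~\ref{le:lin}, the left-hand side in Lemma~\ref{le:growth} would then be at most $CQ^{1/4}\delta$, a contradiction.

So in one continuation this norm reaches $\delta_{j+1}$. Select this continuation, and let $t_{j+1}^*$ be the first time at which this happens. Replace the length of the activation of leaf $j+1$ by $\sigma(t^*_{j+1}-\bar t)$. By Proposition~\ref{pr:ref} iv), this changes nothing up to $t_{j+1}^*$. Thus (S$_{j+1}$) holds.

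No probes are added after $t_{NM}^*$. By \eqref{eq:rate} and \eqref{eq:energy}, $E\le\lambda_1^{O(1)}\delta_{NM}$ up to the end of the last slot, so \eqref{eq:small} persists. Lemma~\ref{le:apriori} then shows that $U^-$ is smooth on $[0,T]$.

\subsection{Finite predictability for the Euler equations}

The properties of the two solutions are now collected. By (S$_{NM}$), they are at distance at least $c\exp(-PR_1)$ at time $t_{NM}^*$. The forces \eqref{eq:force} are bounded in $C^s_{t,x}$ independently of $N$, by Proposition~\ref{pr:ref} i) and the bound for the probes. By \eqref{eq:trigger} and \eqref{eq:delta}, they differ by at most $\lambda_N^{O(1)}\exp(-PR_N)$ in $C^s_{t,x}$, which tends to zero as $N\to\infty$.

By \eqref{eq:glob}, $\bw$ is bounded in $C^1$, and the particle map of $v^-$ is uniformly bi-Lipschitz on $[t_*,T]$. Integrating $D^-\Gamma^-=\phi$ along it shows that $\Gamma^-$ is bounded in $C^{1/2}$ independently of $N$, and in $C^1$ by a constant that depends on $N$ but not on $\gamma_0$. The vorticity of $\bw$ is bounded and has its support in a fixed compact set. So $\bw$ is bounded in $H^1$ and, in ${\mathbb R}^3$, decays uniformly like the inverse square of the distance.

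Finally, the scaling $\bu\mapsto\mu\bu(\mu t,\cdot)$, $\bff\mapsto\mu^2\bff(\mu t,\cdot)$ produces any final time. Choosing $N$ large in terms of $m$, one arrives at the following result.

\begin{Theorem}\label{th:euler}
Let $s\in{\mathbb N}$ and $T>0$. There are constants $B$ and $c_0>0$ and a compact set in $\Omega$ such that the following holds. For every $m\in{\mathbb N}$ there are a constant $L_m$, a smooth function $k_m(t)$, and a space $\mathcal Y_m$ of smooth vector fields of dimension larger than $m$. For every nonzero $\bg\in\mathcal Y_m$ there are smooth forces $\bff^\pm$, supported in the compact set, such that $\bff^--\bff^+$ is a constant multiple of $k_m\bg$ and
$$
\|\bff^\pm\|_{C^s_{t,x}}\le B,\qquad\|\bff^+-\bff^-\|_{C^s_{t,x}}\le\frac1m .
$$
The solutions $\bu^\pm$ of the Euler equations with these forces and zero initial velocity are smooth on $[0,T]$. They satisfy $\|\bu^\pm\|_{C^{1/2}}\le B$ and $\|\nabla\bu^\pm\|_\infty+\|\nabla\bu^\pm\|_0\le L_m$ at all times, and
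\begin{equation}\label{eq:sep}
\max_{0\le t\le T}\|\bu^+(t)-\bu^-(t)\|_0\ge c_0 .
\end{equation}
\end{Theorem}

\begin{remark}
For a given $T$ and large $s$, the radius $B$ cannot be arbitrarily small, because small forces give uniformly Lipschitz, hence stable, solutions. By the above scaling, every $B>0$ is possible if $T$ is large enough.
\end{remark}

\section{The viscous equations and their discretizations}\label{sec:visc}

Let $\bu^E$ be one of the solutions in Theorem~\ref{th:euler}, and let $\bu$ be any Leray--Hopf solution of \eqref{NS} with the same force. The field $\bu^E$ is an admissible test function, since it is solenoidal and tangent to the boundary. Combining the weak formulation with the energy inequality, as in \cite{IP}, gives
$$
\frac12\|(\bu-\bu^E)(t)\|_0^2\le\int_0^t\Bigl(\|\nabla\bu^E\|_\infty\|\bu-\bu^E\|_0^2+2\nu\bigl({\mathbb D}(\bu),{\mathbb D}(\bu^E-\bu)\bigr)\Bigr).
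$$
The last term is at most $\nu L_m^2/2$. By Gronwall's lemma, $\|\bu-\bu^E\|_0^2\le\nu TL_m^2e^{2L_mT}$. Hence there is $\nu_m\in(0,1/m)$, independent of $\bg$, such that
\begin{equation}\label{eq:inviscid}
\|\bu-\bu^E\|_{L^\infty(0,T;L^2)}\le\min\Bigl\{\frac{c_0}4,\frac1m\Bigr\}\qquad\text{for }0<\nu\le\nu_m .
\end{equation}

\subsection{Lower bound for the velocity error}

Consider the grad-div method of \cite{FGJN}, with the viscous term in the form suited to slip conditions. It determines $(\bu_h,p_h):[0,T]\to V_h\times Q_h$ with $\bu_h(0)=\boldsymbol 0$ from
\begin{equation}\label{eq:graddiv}
\begin{split}
(\partial_t\bu_h,\bv_h)&+2\nu({\mathbb D}(\bu_h),{\mathbb D}(\bv_h))+\Bigl((\bu_h\cdot\nabla)\bu_h+\frac12(\nabla\cdot\bu_h)\bu_h,\bv_h\Bigr)\\
&-(p_h,\nabla\cdot\bv_h)+(\nabla\cdot\bu_h,q_h)+\mu(\nabla\cdot\bu_h,\nabla\cdot\bv_h)=(\bff,\bv_h)
\end{split}
\end{equation}
for all $(\bv_h,q_h)\in V_h\times Q_h$. Only one feature of \eqref{eq:graddiv} matters here: at each time the force enters through $\dim V_h$ numbers.

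A \emph{method with $m$ data} is a map $\bff\mapsto\bu_h\in L^\infty(0,T;L^2)$ whose value is determined by one of the following kinds of information.
\begin{itemize}
\item[i)] In the continuous-in-time case, the functions $t\mapsto\mathcal L_i(\bff(t))$, where $\mathcal L_1,\dots,\mathcal L_m$ are linear functionals on smooth vector fields.
\item[ii)] In the fully discrete case, the numbers $\mathcal L_i(\bff)$, where $\mathcal L_1,\dots,\mathcal L_m$ are linear functionals on smooth forces. Examples are point values and the entries of the load vectors at all time levels.
\end{itemize}
The functionals may depend on $\nu$ but not on $\bff$. The way in which $\bu_h$ is computed from them is arbitrary.

Since $\dim\mathcal Y_m>m$, there is a nonzero $\bg\in\mathcal Y_m$ for which the information on $k_m\bg$ vanishes. This is the usual argument of information-based complexity \cite{TWW}. The method then returns the same $\bu_h$ for the two forces of Theorem~\ref{th:euler}. By \eqref{eq:sep}, $\bu_h$ is at distance at least $c_0/2$ from $\bu^+$ or from $\bu^-$. Together with \eqref{eq:inviscid}, this proves the lower bound announced in \eqref{eq:intro}.

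\begin{Theorem}\label{th:num}
Let $s\in{\mathbb N}$ and $T>0$, and let $B$ and $c_0$ be the constants of Theorem~\ref{th:euler}. For every $m$ there is $\nu_m>0$ with the following property. For every $\nu\in(0,\nu_m]$ and every method with $m$ data there is a smooth, compactly supported force with $\|\bff\|_{C^s_{t,x}}\le B$ such that
$$
\|\bu-\bu_h\|_{L^\infty(0,T;L^2)}\ge\frac{c_0}4
$$
for every Leray--Hopf solution $\bu$ of \eqref{NS}. In particular, neither \eqref{eq:graddiv} nor any other such method has an error bound that tends to zero under refinement and depends only on the number of data, on $T$ and on $\|\bff\|_{C^s_{t,x}}$.
\end{Theorem}

\begin{remark}
The failure is not one of approximation. The solutions in Theorem~\ref{th:num} are within $1/m$ of a bounded set of $C^{1/2}$. In the ball, their best approximation error on quasi-uniform meshes is thus $O(h^{1/2}+1/m)$. Nor is the failure caused by a possible non-uniqueness of Leray--Hopf solutions, since all of them satisfy \eqref{eq:inviscid}.
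\end{remark}

\subsection{Two inviscid limits for the same data}

Apply Theorem~\ref{th:euler} with $s+1$ in place of $s$, and choose one pair $\bff_m^\pm$ for each $m$. By the Arzel\`a--Ascoli theorem, both sequences converge in $C^s_{t,x}$ to the same force along a subsequence. The Euler velocities are bounded in $C^{1/2}$ and decay uniformly at infinity, and their time derivatives are bounded in the dual of $H^1$. So they converge in $C([0,T];L^2)$ along a further subsequence. The weak formulation, the energy equality and \eqref{eq:sep} pass to the limit. With \eqref{eq:inviscid}, one obtains the following result.

\begin{Theorem}\label{th:limit}
For every $s\in{\mathbb N}$ and $T>0$ there are a force $\bff\in C^s([0,T]\times\Omega)$ with compact support and two different weak solutions
$$
\bu^\pm\in C([0,T];L^2)\cap L^\infty(0,T;C^{1/2})
$$
of the Euler equations with force $\bff$ and zero initial velocity. Both satisfy $\frac12\|\bu^\pm(t)\|_0^2=\int_0^t(\bff,\bu^\pm)$ for all $t$. There are smooth forces $\bff_m^\pm\to\bff$ in $C^s_{t,x}$ and viscosities $\nu_m\to0$ such that any Leray--Hopf solutions of \eqref{NS} with data $(\nu_m,\bff_m^\pm)$ converge to $\bu^\pm$ in $L^\infty(0,T;L^2)$.
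\end{Theorem}

\begin{remark}
In the time scale of Section~\ref{sec:ref}, both limits equal $U_n$ for $t\le t_n$. They are therefore smooth and identical before $t_\infty=\lim t_n$. The disturbance \eqref{eq:trigger} acts at times that tend to $t_\infty$. However small it is, it reaches a fixed size before the time $T$. This is the finite predictability time of \cite{Lorenz}.
\end{remark}

\section{Summary}\label{sec:sum}

The question was whether the norms of the solution in viscosity-independent error bounds, such as those of \cite{FGJN}, can be replaced by norms of the data. In three dimensions they cannot, for any finite order of smoothness. Arbitrarily small changes of a force in $C^s$ produce a fixed change of the velocity in $L^2$ as $\nu\to0$. As a consequence, no method that samples the force linearly converges uniformly in the viscosity on bounded sets of $C^s$ forces, and the inviscid limit with forces converging in $C^s$ is not unique. Hypotheses on the solution, or a restriction on the size of the data or on the final time, are thus unavoidable in this theory.

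The results have the following limits. They are worst-case statements for specially designed forces, and the constants are not of practical size. The order $s$ is arbitrary but finite, and the limiting force depends on it. Methods whose functionals are adapted to the force are not covered by Theorem~\ref{th:num}. The difference $\bu^--\bu^+$ has a far field, and the proof needs it to remain axisymmetric and free of no-slip layers. For this reason the periodic box and no-slip walls, the setting of \cite{FGJN}, are not covered and remain open.

\end{document}
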